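# The critical norm conjecture for the defocusing intercritical nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the defocusing nonlinear Schrödinger equation in any dimension $d\ge1$, with any power strictly between the mass-critical and energy-critical ones. We prove that every solution that stays bounded in the critical Sobolev space is global and scatters. No symmetry is assumed.

## 1. Introduction

Consider
$$
(i\partial_t+\Delta)u=|u|^pu\quad\text{on } I\times\mathbb R^d,\qquad s=s_c:=\frac d2-\frac2p. \tag{1.1}
$$
As in [7], a *solution* belongs to $C(J;\dot H^s)\cap L^{p(d+2)/2}(J\times\mathbb R^d)$ for every compact interval $J\subset I$ and satisfies Duhamel's formula. The *critical norm conjecture* asserts that a maximal solution bounded in $\dot H^s$ is global and scatters. For $0<s<1$, the main known cases are the following (see also [22]).

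| Dimension | Regularity | Data | Reference |
|---|---|---|---|
| $d=3$ | $s=1/2$ | general | Kenig–Merle [11] |
| $d\ge4$ | $s=1/2$ | general | Murphy [14] |
| $d=2$ | $s=1/2$ | general | Yu [23] |
| $d=3,4,5$ | subranges of $[1/2,1)$ | general | Murphy [15] |
| $d\ge5$ | $1/2<s<1$ | general | Gao–Zhao [8] |
| $d=3$ | the remaining $s\in(0,1)$ | radial | Murphy [16] |
| $d\ge4$ | $0<s<1/2$ | radial | Gao–Miao–Yang [7] |

The recent papers [13, 20, 21] prove scattering without an a priori bound, but they require data in $H^\sigma$ with $\sigma>s_c$. They do not cover the critical space.

We prove the conjecture in the whole intercritical range.

**Theorem 1.1.** *Let $d\ge1$ and $p>0$ satisfy $0<s<1$. There is a function $C:[0,\infty)\to[0,\infty)$ such that every solution of (1.1) with $\sup_{t\in I}\|u(t)\|_{\dot H^s}\le A$ satisfies*
$$
\iint_{I\times\mathbb R^d}|u|^{p(d+2)/2}\,dx\,dt\le C(A).
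$$
*In particular, if a maximal solution is bounded in $\dot H^s$ on $[t_0,\sup I)$, then $\sup I=\infty$ and $e^{-it\Delta}u(t)$ converges in $\dot H^s$ as $t\to\infty$. The same holds backward in time.*

This removes the radial assumption from the theorem of Gao–Miao–Yang, together with the restrictions $d\ge4$ and $s<1/2$. To my knowledge, no nonradial case with $0<s<1/2$ was known in any dimension. The theorem also settles the remaining cases with $1/2<s<1$, including $d=2$. The a priori bound remains a hypothesis, as it is in the conjecture, and we do not treat $s>1$.

**Method.** We follow the compactness and rigidity scheme of Kenig–Merle [11], in the form given by Killip–Tao–Visan [12]. Section 3 proves the reduction to an almost periodic solution for all our $(d,p)$. There are two new steps.

1. A global almost periodic solution with bounded frequency scale has finite energy (Section 4). As in the radial argument of [12], we separate incoming and outgoing waves. Radial decay is replaced by a Strichartz estimate on moving half-spaces.
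2. No finite-energy solution is soliton-like, even if its mass is infinite (Section 5). For $d\ge2$ we use no Morawetz inequality. We apply a Sobolev-type inequality to the time-integrated stress tensor. This step is inspired by Serre's compensated integrability [19] and Allard's constancy lemma [1].

## 2. Preliminaries

Write $L=i\partial_t+\Delta$, $F(z)=|z|^pz$ and $D_hf=f(\cdot+h)-f$. **A norm without a subscript is the $\dot H^s$ norm.** Thus
$$
\|f\|^2=c\int\|D_hf\|_2^2\,d\sigma(h),\qquad d\sigma=|h|^{-d-2s}dh .
$$
For $N>0$, let $P_{\le N}$, $P_{>N}$ and $P_N=P_{\le N}-P_{\le N/2}$ be the usual smooth radial Littlewood–Paley operators. We write $u_N=P_Nu$, and so on. Set
$$
m=\frac{dp}2,\qquad r=p+2,\qquad \frac2q=\frac d2-\frac dr,\qquad a=\frac r{1-s}.
$$
Then $\dot H^s\subset L^m$, and
$$
2<m<r<\tfrac{p(d+2)}2,\qquad 2<q<a,\qquad \frac2a=\frac2q-s=\frac dm-\frac dr,\qquad \frac1{q'}=\frac1q+\frac pa .
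$$
We use the spaces (compare Kato [10])
$$
X=L^a_tL^r_x,\qquad Y=L^{a/(p+1)}_tL^{r'}_x,\qquad S=L^q_tL^r_x,\qquad S'=L_t^{q'}L_x^{r'} .
$$
The norm of $f$ on a spacetime set $\Omega$ is the norm of $1_\Omega f$. An interval $J$ stands for $J\times\mathbb R^d$. Hölder's inequality gives
$$
\||f|^pg\|_Y\le\|f\|_X^p\|g\|_X,\quad \||f|^pg\|_{S'}\le\|f\|_X^p\|g\|_S,\quad \|G\|_{S'(J)}\le|J|^{s/2}\|G\|_{Y(J)}. \tag{2.1}
$$

Call $(\tilde q,\tilde r)$ *admissible* if $2/\tilde q=d/2-d/\tilde r$, $\tilde q>2$ and $2\le\tilde r<\infty$. The Strichartz estimates [2] state that
$$
\|z\|_{L^{\tilde q}_tL^{\tilde r}_x}\lesssim\|z(t_0)\|_2+\|Lz\|_{S'}. \tag{2.2}
$$
Local smoothing [5] and the Christ–Kiselev lemma [3] give, for a ball $B$,
$$
\|P_{>R}z\|_{L^2(J\times B)}\lesssim_{|B|}R^{-1/2}\big(\|z(t_0)\|_2+\|Lz\|_{S'(J)}\big). \tag{2.3}
$$
The dispersive estimate $\|e^{it\Delta}\|_{L^{r'}\to L^r}\lesssim|t|^{-2/q}$ and the identity $1-\frac{p+1}a=\frac2q-\frac1a$ show that
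$$
e^{it\Delta}\varphi\in Y^*\quad\text{for every Schwartz function }\varphi. \tag{2.4}
$$
Let $\|f\|_{\mathcal B}=\sup_{N>0}N^{-2/p}\|P_Nf\|_\infty$. Then
$$
\|z\|_X+\sup_t\|z(t)\|_{\mathcal B}\lesssim\|z(t_0)\|+\|Lz\|_Y. \tag{2.5}
$$
For the free evolution, this follows from (2.2) and the Sobolev and Bernstein inequalities. For the Duhamel term, the $X$ bound follows from the dispersive estimate and Hardy–Littlewood–Sobolev. The $\mathcal B$ bound follows from (2.4) by scaling and translation.

Finally, Hölder's inequality and the refined Sobolev inequality [9] give, for some $\gamma\in(0,1)$,
$$
\|u\|_X\le\|u\|_{L^\infty_tL^m_x}^{\gamma}\|u\|_{L_{t,x}^{p(d+2)/2}}^{1-\gamma},\qquad \|f\|_m\lesssim\|f\|^{2/m}\|f\|_{\mathcal B}^{1-2/m}. \tag{2.6}
$$

**Lemma 2.1.**

(a) *Solutions are exactly the functions that lie in $X$ locally in time and satisfy Duhamel's formula with data in $\dot H^s$. They are determined by their data.*

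(b) *If $\|e^{i(t-t_0)\Delta}\phi\|_{X(J)}=\delta$ is small enough, the solution with $u(t_0)=\phi$ exists on $J$ and $\|u\|_{X(J)}\le2\delta$. It depends continuously on $\phi$ in $X(J)$.*

(c) *If $u$ is a solution with $\|u\|_{X(J)}\le M$, then for all $h$, all $t_0\in J$ and all admissible pairs,*
$$
\|D_hu\|_{L^{\tilde q}_tL_x^{\tilde r}(J)}+\|D_hF(u)\|_{S'(J)}\lesssim_M\|D_hu(t_0)\|_2 .
$$
*Moreover $\sup_J\|u(t)\|+\|u\|_{L_{t,x}^{p(d+2)/2}(J)}\lesssim_M\|u(t_0)\|$, and $e^{-it\Delta}u(t)$ has limits in $\dot H^s$ at the endpoints of $J$.*

*Proof.* Existence, uniqueness and continuous dependence in $X$ follow from (2.1), (2.5) and the contraction principle.

Let $u\in X(J)$ satisfy Duhamel's formula. By (2.1) and (2.2), $D_hu\in S$ on bounded intervals. We have
$$
|D_hF(u)|\lesssim\big(|u|^p+|u(\cdot+h)|^p\big)|D_hu|. \tag{2.7}
$$
Splitting $J$ into $O_M(1)$ intervals of small $X$ norm and applying (2.2) gives the first estimate in (c).

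Now take $L^2(d\sigma)$ norms. This gives the $\dot H^s$ bound, and dominated convergence gives continuity in $\dot H^s$ and the limits. For $\tilde q=p(d+2)/2$, Minkowski's inequality and the embedding $\dot B^s_{\tilde r,2}\subset L^{\tilde q}$ give the spacetime bound. Conversely, solutions lie in $X$ locally in time by (2.6). ∎

In particular, if a maximal solution has finite $X$ norm near an endpoint of its lifespan, then that endpoint is infinite and the solution scatters there.

## 3. Reduction to an almost periodic solution

An *approximate solution* on a compact interval $J$ is a function $w\in C(J;\dot H^s)\cap X(J)$ with $e(w):=Lw-F(w)\in Y(J)$. By (2.5) and a continuity argument,
$$
\|w\|_X\lesssim\|w(t_0)\|+\|e(w)\|_Y\quad\text{whenever the right side is small.} \tag{3.1}
$$
Call $A>0$ *good* if there are $\varepsilon,M>0$ such that every approximate solution with $\sup_t\|w(t)\|\le A$ and $\|e(w)\|_Y\le\varepsilon$ satisfies $\|w\|_X<M$. Let $A_c$ be the supremum of the good numbers. By (3.1), $A_c>0$.

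By Lemma 2.1, Theorem 1.1 follows if $A_c=\infty$. **We assume from now on that $A_c<\infty$, and derive a contradiction.**

A *critical solution* is a maximal solution with $\sup_t\|u(t)\|\le A_c$ whose $X$ norm is infinite in both time directions.

**Proposition 3.1.** *Let $u_n$ be approximate solutions on $I_n\ni0$ with $\|e(u_n)\|_Y\to0$ and $\limsup_n\sup_t\|u_n(t)\|\le A_c$. Suppose that their $X$ norms on both sides of $t=0$ tend to infinity, and that $u_n(0)\rightharpoonup\phi\ne0$ in $\dot H^s$.*

*Then the maximal solution $v:I\times\mathbb R^d\to\mathbb C$ with $v(0)=\phi$ is critical. If the $u_n$ are exact solutions, then $u_n\to v$ in $X(J)\cap C(J;\dot H^s)$ for every compact $J\subset I$.*

*Proof.* Put $w_n=u_n-v$.

*Step 1: decoupling.* Let $J\subset I$ be an interval $[0,T]$ or $[0,\infty)$ with $\|v\|_{X(J)}<\infty$. By Lemma 2.1(c), $c:=\inf_J\|v(t)\|>0$. Choose $A<A_c$ with $A^2>A_c^2-c^2$, and let $M$ be the constant associated with the good number $A$. Let $J_n=[0,T_n]$ be the largest such subinterval of $J\cap I_n$ with $\|w_n\|_{X(J_n)}\le M$. We claim that
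$$
\|e(w_n)\|_{Y(J_n)}\to0,\qquad \sup_{t\in J_n}|\langle w_n(t),v(t)\rangle_{\dot H^s}|\to0. \tag{3.2}
$$
It suffices to prove this along a subsequence of an arbitrary subsequence. So assume $T_n\to T_\infty\in[0,\infty]$.

The functions $Lu_n$ are bounded in $Y(J_n)$. By Rellich and Arzelà–Ascoli, a subsequence of $u_n$ converges in $C_{\rm loc}([0,T_\infty);L^2_{\rm loc})$ and almost everywhere. The limit lies in $X$ and satisfies Duhamel's formula with data $\phi$, so it equals $v$. Hence $W_n:=1_{J_n}w_n\to0$ almost everywhere.

We have
$$
|F(v+W_n)-F(v)-F(W_n)|\lesssim|v|^p|W_n|+|v||W_n|^p .
$$
Fix $\eta>0$ and let $E_n=\{|W_n|>\eta|v|\}$. Off $E_n$, the right side is at most $(\eta+\eta^p)|v|^{p+1}$. On $E_n$, its $Y$ norm tends to zero, because $\|1_{E_n}v\|_X\to0$ by dominated convergence. This proves the first claim in (3.2).

Next, $|F(v+W_n)-F(v)|$ is bounded in the reflexive space $Y$ and tends to zero almost everywhere, hence weakly. By (2.4) and Duhamel's formula, $\sup_{J_n}|\langle e^{-it\Delta}w_n(t),\varphi\rangle|\to0$ for every Schwartz $\varphi$. The set $\{e^{-it\Delta}v(t):t\in J\}$ is precompact in $\dot H^s$ by Lemma 2.1(c). The second claim follows.

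*Step 2: $v$ is critical.* By (3.2), $\sup_{J_n}\|w_n\|\le A$ for large $n$. Since $A$ is good, $\|w_n\|_{X(J_n)}<M$, and so $J_n=J\cap I_n$. Thus $\|u_n\|_{X(J\cap I_n)}$ is bounded. This forces $J\subset I_n$ for large $n$, and in particular $J\ne[0,\infty)$.

The same argument applies to negative times. Hence $v$ has infinite $X$ norm in both directions, and (3.2) holds on every compact subinterval of $I$. Therefore
$$
\|v(t)\|^2+\limsup_n\|w_n(t)\|^2\le A_c^2\qquad(t\in I).
$$
So $v$ is critical. Every number below $A_c$ is good, so $\sup_I\|v\|=A_c$. Consequently
$$
\inf_{t_*\in I}\limsup_n\|w_n(t_*)\|=0. \tag{3.3}
$$
Apply (3.1) on intervals containing such times $t_*$. We obtain $w_n\to0$ in $X(J)$ for every compact $J\subset I$.

*Step 3: strong convergence.* Let the $u_n$ be exact solutions, and let $J\ni0$ be compact. By (2.1), $Lw_n\to0$ in $S'(J)$. Hence, for each $t_*\in I$,
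$$
w_n(t)-e^{i(t-t_*)\Delta}w_n(t_*)\to0 \tag{3.4}
$$
in $C(J;L^2)$. With (3.3), this gives $P_{\le R}w_n\to0$ in $C(J;\dot H^s)$ for each $R$.

Write $D_hF(u)=\mathcal A_h(u)D_hu$, where $\mathcal A_h(u)=\int_0^1F'(u+\lambda D_hu)\,d\lambda$ and $F'$ is the real derivative. Then
$$
LD_hw_n=\mathcal A_h(v)D_hw_n+\big(\mathcal A_h(u_n)-\mathcal A_h(v)\big)D_hu_n .
$$
We have $|F'(z)-F'(z')|\lesssim|z-z'|^\alpha(|z|+|z'|)^{p-\alpha}$ with $\alpha=\min(1,p)$. So the last term has $S'(J)$ norm $o(1)\|D_hu_n(0)\|_2$, uniformly in $h$.

For the first term, approximate $|v|^p$ in $L_t^{a/p}L_x^{r/p}$ by bounded functions of compact support. Using (2.2), (2.3) and $q',r'<2$, we find for each $\eta>0$ constants $R$ and $C_\eta$, independent of $h$, such that
$$
\|\mathcal A_h(v)z\|_{S'(J)}\le\eta\big(\|z(0)\|_2+\|Lz\|_{S'(J)}\big)+C_\eta\|P_{\le R}z\|_{L^2_{t,x}(J)}.
$$
Take $z=D_hw_n$, absorb the term $\eta\|Lz\|_{S'}$, and take $L^2(d\sigma)$ norms. Letting $n\to\infty$ and then $\eta\to0$ gives
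$$
\int\|LD_hw_n\|_{S'(J)}^2\,d\sigma\to0 .
$$
Since $J$ is arbitrary, (3.4) holds in $C(J;\dot H^s)$. Now (3.3) finishes the proof. ∎

**Lemma 3.2.** *Critical solutions exist. There is $c_0>0$ such that $\|u(t)\|_{\mathcal B}>c_0$ for every critical solution $u$ and every $t$ in its lifespan.*

*Proof.* Fix a small $\delta>0$. Suppose that $u_n$ are approximate solutions on $K_n$, uniformly bounded in $\dot H^s$, with $\|u_n\|_{X(K_n)}=\delta$ and $\|e(u_n)\|_Y\to0$. Let $\tilde u_n$ be the exact solution with the same data at the left endpoint.

By (2.5) and Lemma 2.1(b), $\tilde u_n$ exists on $K_n$, and $u_n-\tilde u_n\to0$ in $X\cap L^\infty_t\mathcal B$. By (2.6) and Lemma 2.1(c), $\sup_{K_n}\|\tilde u_n\|_{\mathcal B}\gtrsim1$. After scaling and translating, we therefore have $0\in K_n$ and $|P_1u_n(0,0)|\gtrsim1$. So a subsequence of $u_n(0)$ has a nonzero weak limit.

Since $A_c+1/n$ is not good, there are approximate solutions bounded by $A_c+1/n$ with $\|e(u_n)\|_Y\le1/n$ and $\|u_n\|_X\ge n$. Choose $K_n$ as above so that the $X$ norms on both sides of $K_n$ diverge. Proposition 3.1 then yields a critical solution.

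Now suppose that $u_n$ are critical and $\|u_n(t_n)\|_{\mathcal B}\to0$. Choose $K_n$ with left endpoint $t_n$, and normalize as above. By Proposition 3.1, a subsequence converges to a critical solution $v$. Pick $t'<0$ with $\|v\|_{X([t',0])}>\delta$. Then $t_n\in[t',0]$ for large $n$. Hence $v$ vanishes at some time, which is impossible. ∎

Call $(N,x)$ a *frame* for $f$ if $N^{-2/p}|P_Nf(x)|\ge c_0$. As $f$ ranges over a compact subset of $\dot H^s$, its frames stay in a compact subset of $(0,\infty)\times\mathbb R^d$.

Let $\mathcal K$ be the set of initial data of critical solutions for which $(1,0)$ is a frame. Then $0\notin\mathcal K$. By Proposition 3.1, $\mathcal K$ is compact in $\dot H^s$. By Lemma 2.1(b), the solutions with data in $\mathcal K$ exist on a common interval $[-\delta_0,\delta_0]$, with $\delta_0\le1$. By Proposition 3.1 again, their values on this interval form a compact set.

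Hence, for any critical solution $u$ on $I$ and any choice of frames $(N(t),x(t))$ for $u(t)$:

* **(A1)** $N(t)^{-2/p}u(t,x(t)+\cdot/N(t))\in\mathcal K$.
* **(A2)** For $\delta\le\delta_0$, the interval $J_\delta(t)=\{t':|t'-t|\le\delta N(t)^{-2}\}$ lies in $I$. On it, $N(t')\sim N(t)$ and $|x(t')-x(t)|\lesssim N(t)^{-1}$. The norm $\|u\|_{X(J_\delta(t))}$ is bounded and tends to zero as $\delta\to0$, uniformly in $t$.

**Proposition 3.3.** *There is a critical solution with $I=\mathbb R$ and with frames satisfying $N(t)\le1$.*

*Proof.* Take any critical solution. We first show that $N(t)^2\operatorname{dist}(t,\partial I)$ is unbounded, where the distance is $\infty$ if $I=\mathbb R$.

Otherwise we may assume that $\inf I=0$ and, by (A2), that $N(t)\sim t^{-1/2}$ for small $t$. Then $\|u\|_{X([t/2,t])}\lesssim1$, so $\|F(u)\|_{S'((0,t])}\lesssim t^{s/2}$ by (2.1). By (A1), $u(t)\rightharpoonup0$ as $t\to0$. Duhamel's formula now gives $u\in C([0,t];L^2)\cap S([0,t])$ with $u(0)=0$. Thus
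$$
\|u(t)\|_2^2=2\operatorname{Im}\int_0^t\!\!\int\bar uF(u)=0,
$$
a contradiction.

We now use the doubling argument of [18]. Given $k$, choose $t^0$ with $\operatorname{dist}(t^0,\partial I)>2kN(t^0)^{-2}$. As long as possible, choose $t^{j+1}$ with
$$
|t^{j+1}-t^j|\le kN(t^j)^{-2},\qquad N(t^{j+1})>2N(t^j).
$$
All the times involved lie within $\frac43kN(t^0)^{-2}$ of $t^0$. There $N$ is bounded, by (A2), so the process stops.

Rescaling at the last point gives a critical solution $u_k$ with $u_k(0)\in\mathcal K$ and $N_k\le2$ on $[-k,k]$. A subsequence converges to a critical solution, by Proposition 3.1. Passing to limits of frames, this solution has a frame with $N(t)\le2$ at each time. It is global by (A2). One more rescaling gives $N\le1$. ∎

## 4. Finite energy

Let $u$ be given by Proposition 3.3. Then
$$
\sup_t\|u\|_{X([t,t+1])}\lesssim1, \tag{4.1}
$$
$$
N(t)^{-1}+|x(t)-x(t_0)|\lesssim N(t_0)^{-2}+|t-t_0|, \tag{4.2}
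$$
$$
e^{-it\Delta}u(t)\rightharpoonup0\quad\text{in }\dot H^s\text{ as }t\to\pm\infty. \tag{4.3}
$$
The bound (4.1) is immediate from (A2).

For (4.2) with $t>t_0$, put $t_{j+1}=t_j+\delta_0N(t_j)^{-2}$ and let $t\in[t_k,t_{k+1})$. By (A2) and $N\le1$, the left side is
$$
\lesssim\sum_{j\le k}N(t_j)^{-1}\lesssim N(t_0)^{-2}+\sum_{j<k}N(t_j)^{-2}\lesssim N(t_0)^{-2}+|t-t_0|.
$$

For (4.3), pair $u(t)$ with $e^{it\Delta}\varphi$, where $\hat\varphi\in C_c^\infty(\mathbb R^d\setminus\{0\})$. Approximate $\mathcal K$ by finitely many functions of the same kind. The resulting pairings vanish unless $N(t)\sim1$, and in that case they are $O(|t|^{-d/2})$.

### 4.1. Strichartz estimates on moving half-spaces

For an interval $J\subset(0,\infty)$, put
$$
\Omega(J,\lambda)=\{(t,x):t\in J,\ x_1>\lambda t\},\qquad |J|_*=\int_Jt^{-2}\,dt .
$$

**Lemma 4.1.** *For each compact interval $J\subset(0,\infty)$ there is a probability measure $\nu_J$ on $J$ with the following property. If $\ell\ge|J|_*^{1/2}$, $z\in C(J;L^2)$ and $Lz\in S'(J)$, then*
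$$
\|z\|_{S(\Omega(J,\lambda+\ell))}\lesssim\int\|z(t)\|_2\,d\nu_J+\|Lz\|_{S'(\Omega(J,\lambda))}.
$$
*The constant depends only on $d$ and $p$.*

*Proof.* By (2.2), we may subtract the Duhamel integral of $1_{\Omega(J,\lambda)}Lz$. So assume $Lz=0$ on $\Omega(J,\lambda)$. Write
$$
z(t,x)=t^{-d/2}e^{i|x|^2/4t}Z(-1/t,x/t).
$$
This pseudoconformal transformation preserves the free equation and the $L^2$ and $S$ norms. It maps $\Omega(J,\lambda)$ to $J'\times\{y_1>\lambda\}$, where $|J'|=|J|_*$.

After a translation and an $L^2$-preserving dilation, it suffices to prove the following. If $J'=[\tau_1,\tau_2]$ has length at most $1$ and $LZ=0$ for $y_1>0$, then
$$
\|Z\|_{S(J'\times\{y_1>1\})}\lesssim\|Z(\tau_1)\|_2+\|Z(\tau_2)\|_2+\int_{J'}\|Z(\tau)\|_2\,d\tau. \tag{4.4}
$$
Indeed, we can then take $\nu_J$ to be the average of the two endpoint masses and $|J|_*^{-1}t^{-2}dt$.

Let $\chi(y_1)$ be smooth, equal to $0$ for $y_1\le1/4$ and to $1$ for $y_1\ge1/2$. Then
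$$
L(\chi Z)=2\partial_1(\chi'Z)-\chi''Z .
$$
Choose a smooth partition $1=\pi_-+\pi_+$ on $\mathbb R$, with supports in $(-\infty,1]$ and $[-1,\infty)$ respectively. Apply Duhamel's formula to $\pi_-(-i\partial_1)(\chi Z)$, starting from $\tau_1$. The free term is controlled by (2.2).

The integral term involves the one-dimensional kernels
$$
\int e^{iy\xi-i\tau\xi^2}\xi^j\pi_-(\xi)\,d\xi,\qquad j=0,1,\quad0\le\tau\le1 .
$$
These are $O(y^{-3})$ for $y\ge1/2$. On $|\xi|\le2$, integrate by parts against $e^{iy\xi}$. On $\xi\le-1$, the phase has derivative $y+2\tau|\xi|$, so each integration by parts gains a factor $(y|\xi|)^{-1}$.

Write $y=(y_1,y')$, and let $\Delta'$ be the Laplacian in $y'$. For $y_1>1$, the integral term is therefore bounded by
$$
Cy_1^{-3}\int_{J'}\int_{1/4}^{1/2}\big|e^{i(\tau-\tau')\Delta'}Z(\tau',w,\cdot)(y')\big|\,dw\,d\tau' .
$$
The $(d-1)$-dimensional Strichartz estimate with space exponent $r$ has time exponent larger than $q$. Since $|J'|\le1$, Minkowski's inequality bounds the $S$ norm of this expression by $C\int_{J'}\|Z\|_2\,d\tau$. When $d=1$ there is no variable $y'$, and this bound is immediate.

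The piece $\pi_+(-i\partial_1)(\chi Z)$ is treated in the same way, starting from $\tau_2$. This proves (4.4). ∎

Put $\omega(h)=\sup_t\|D_hu(t)\|_2$. This is finite, since $\omega(h)\lesssim|h|^s$.

**Lemma 4.2.** *For every $\varepsilon>0$ there are $\delta>0$ and $\Lambda\ge1$ such that the following holds for every $t_0\in\mathbb R$. Translate $(t_0,x(t_0))$ to the origin, and put*
$$
t_*=\delta N(0)^{-2}\ge\delta,\qquad U=\big([0,t_*]\times\mathbb R^d\big)\cup\Omega([t_*,\infty),\Lambda).
$$
*Then $\|D_hF(u)\|_{S'(U)}\le\varepsilon\,\omega(h)$ for all $|h|\le1$.*

*Proof.* By (A2), (2.7) and Lemma 2.1(c), we can fix $\delta$ so that $[0,t_*]\times\mathbb R^d$ contributes at most $\varepsilon\omega(h)/2$.

Let $\eta>0$ be small. By (4.2), $N(t)^{-1}+|x(t)|\lesssim t/\delta$ for $t\ge t_*$. By (A1), there is thus $\lambda_0=\lambda_0(\eta,\delta)\ge1$ such that
$$
\|u(t)\|_{L^m(x_1>\lambda_0t)}\le\eta\qquad(t\ge t_*). \tag{4.5}
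$$

*Step 1: an interpolation inequality.* Let $H=\{x_1>c\}$. Average the identity $f(x)=f(x+h)-D_hf(x)$ over $\{|h|<\rho,\ h_1>0\}$. The Young and Cauchy–Schwarz inequalities give
$$
\|f\|_{L^r(H)}\lesssim\rho^{-2/a}\|f\|_{L^m(H)}+\rho^s\Big(\int_{h_1>0}\|D_hf\|_{L^r(H)}^2\,d\sigma\Big)^{1/2}.
$$
Define
$$
G(J,\lambda)=\Big(\int_{h_1>0}\|D_hu\|_{S(\Omega(J,\lambda))}^2\,d\sigma\Big)^{1/2},\qquad \theta=\frac qa=\frac{2/a}{2/a+s}.
$$
Optimize in $\rho$, integrate in time, and use (4.5) and Minkowski's inequality. This gives
$$
\|u\|_{X(\Omega(J,\lambda))}\lesssim\eta^{1-\theta}G(J,\lambda)^\theta\qquad\text{for }J\subset[t_*,\infty),\ \lambda\ge\lambda_0. \tag{4.6}
$$

*Step 2: induction on scales.* Fix $T>t_*$ and put
$$
g(\ell)=\sup\{G(J,\lambda_0+2\ell):J\subset[t_*,T],\ |J|_*\le\ell^2\}.
$$
Splitting such a $J$ into four intervals of equal $|\cdot|_*$ measure gives $G(J,\lambda_0+\ell)\le4g(\ell/2)$.

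Apply Lemma 4.1 to $D_hu$ with $\lambda=\lambda_0+\ell$, and take the $L^2(d\sigma)$ norm over $h_1>0$. Translation by such $h$ maps $\Omega(J,\lambda)$ into itself. So (2.7) and (4.6) give
$$
g(\ell)\le C_1+C\eta^{p(1-\theta)}g(\ell/2)^{1+p\theta}.
$$
The constants do not depend on $T$, $t_0$, $\delta$ or $\eta$.

If $\ell\le1/T$, then $|J|\le1$. In that case (4.1) and Lemma 2.1(c) give $g(\ell)\le C_1$, after enlarging $C_1$. For small $\eta$, induction therefore gives $g(\ell)\le2C_1$ for all $\ell$.

Since $|[t_*,T]|_*\le1/\delta$, we may take $\ell=\delta^{-1/2}$ and let $T\to\infty$. By (4.6),
$$
\|u\|_{X(\Omega([t_*,\infty),\,\lambda_0+2\delta^{-1/2}))}\lesssim\eta^{1-\theta}.
$$

*Step 3: a single difference.* Let $\lambda_1=\lambda_0+2\delta^{-1/2}+\delta^{-1}$ and $|h|\le1$. Since $t_*\ge\delta$, both $u$ and $u(\cdot+h)$ have $X$ norm $O(\eta^{1-\theta})$ on $\Omega([t_*,\infty),\lambda_1)$.

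Let $g_h(\ell)$ be the supremum of $\|D_hu\|_{S(\Omega(J,\lambda_1+2\ell))}$ over the same intervals $J$ as in Step 2. For fixed $T$ this is a bounded function of $\ell$. Lemma 4.1 gives
$$
g_h(\ell)\le C\omega(h)+C\eta^{p(1-\theta)}g_h(\ell/2).
$$
Hence $g_h\le2C\omega(h)$ for small $\eta$. Set $\Lambda=\lambda_1+2\delta^{-1/2}$ and let $T\to\infty$. By (2.7),
$$
\|D_hF(u)\|_{S'(\Omega([t_*,\infty),\Lambda))}\lesssim\eta^{p(1-\theta)}\omega(h).
$$
Choosing $\eta$ small finishes the proof. ∎

### 4.2. The gain of regularity

**Proposition 4.3.** *We have $\sup_t\|\nabla u(t)\|_2<\infty$, and $\sup_t\|\nabla P_{>K}u(t)\|_2\to0$ as $K\to\infty$.*

*Proof.* Fix $\varepsilon$, $t_0$ and $|h|\le1$. Translate as in Lemma 4.2, and let $z=D_hu$. Let $\psi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. For $K\ge2\Lambda$ and $\|g\|_2=1$, put
$$
Q=\psi(-i\partial_1/K),\qquad \Phi(t)=e^{it\Delta}Q(1_{x_1>0}\,g).
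$$
By (4.3), $e^{-it\Delta}z(t)\rightharpoonup0$ in $L^2$. Duhamel's formula therefore gives
$$
|\langle1_{x_1>0}Qz(0),g\rangle|\le\int_0^\infty\!\!\int|D_hF(u)|\,|\Phi|\,dx\,dt. \tag{4.7}
$$
The region $U$ contributes $O(\varepsilon\omega(h))$, by Lemma 4.2 and (2.2).

In the remaining region, $t\ge t_*\ge\delta$ and $x_1\le Kt/2$. For $y\le Kt/2$ and $\xi\ge K/2$, we have $2t\xi-y\gtrsim t\xi+|y|$. Repeated integration by parts gives, for every $n\ge2$,
$$
\Big|\int e^{iy\xi-it\xi^2}\psi(\xi/K)\,d\xi\Big|\lesssim_nK(K^2t+K|y|)^{-n}\qquad(y\le Kt/2).
$$
By Young's inequality in $x_1$ and unitarity in the other variables,
$$
\|\Phi(t)\|_{L^2(x_1\le Kt/2)}\lesssim_n(K^2t)^{1-n}.
$$
Interpolate this with (2.2) for an admissible pair with $\tilde r>r$, taking $n$ large. On $\{t_*+k\le t\le t_*+k+1,\ x_1\le Kt/2\}$, the $S$ norm of $\Phi$ is then $O\big((K^2(\delta+k))^{-2}\big)$.

On each unit time interval, $\|D_hF(u)\|_{S'}\lesssim\omega(h)$ by (4.1) and Lemma 2.1(c). Summing over $k\ge0$, we see that (4.7) is $O(\varepsilon\omega(h))$ once $K=K(\varepsilon)$ is large. Thus
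$$
\|1_{x_1>0}Qz(0)\|_2\lesssim\varepsilon\omega(h).
$$
The same argument for the solution $\bar u(-t,-x)$, with $-h$ in place of $h$, bounds $1_{x_1<0}Qz(0)$. We may also permute and reflect the coordinates. Since $t_0$ was arbitrary, after enlarging $K(\varepsilon)$ we get
$$
\sup_t\big\|1_{|\xi|\ge K(\varepsilon)}\widehat{D_hu}(t)\big\|_2\le C\varepsilon\,\omega(h)\qquad(|h|\le1), \tag{4.8}
$$
where $C$ does not depend on $\varepsilon$ or $h$.

The frequencies $|\xi|\le K$ contribute $O(K^{1-s}|h|)$ to $\omega(h)$. Fixing one small $\varepsilon$ and absorbing gives $\omega(h)\lesssim|h|$. This is the first assertion. For the second, divide (4.8) by $|h|$ and let $h\to0$ along the coordinate axes. ∎

**Corollary 4.4.** *The set $\{u(t,x(t)+\cdot):t\in\mathbb R\}$ has compact closure in $\dot H^s\cap\dot H^1$, and this closure does not contain $0$. Moreover $|x(t)-x(t')|\lesssim1+|t-t'|$.*

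*Proof.* Since $s<2/q<1$, we have $\dot H^s\cap\dot H^1\subset\dot H^{2/q}\subset L^r$. So the energy $E(u)=\frac12\|\nabla u\|_2^2+\frac1r\|u\|_r^r$ is finite.

The energy is also conserved. The $H^1$ solutions with data $P_{>1/n}u(t_0)$ conserve energy [2]. By Lemma 2.1(b) and Duhamel's formula, they converge to $u(t)$ in distributions for $|t-t_0|\le\delta_0$, after decreasing $\delta_0$ if necessary. Weak lower semicontinuity gives $E(u(t))\le E(u(t_0))$. Exchanging the two times gives equality.

Suppose that $N(t_n)\to0$. By (A1), $\nabla P_{\le K}u(t_n)\to0$ in $L^2$ for each $K$. By Proposition 4.3, $\nabla u(t_n)\to0$ in $L^2$. Interpolation with the $\dot H^s$ bound gives $E(u(t_n))\to0$, so $u=0$. This is a contradiction.

Hence $N(t)\sim1$. The assertions now follow from (A1), (4.2) and Proposition 4.3. ∎

## 5. There are no soliton-like solutions

We show that no solution has the properties in Corollary 4.4. Implicit constants may now depend on $u$. Define the stress tensor
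$$
\Theta=4\operatorname{Re}(\nabla\bar u\otimes\nabla u)+\frac{2p}{p+2}|u|^{p+2}\,\mathrm{Id}.
$$
If $Lv=G$ and $j=2\operatorname{Im}(\bar v\nabla v)$, a direct computation gives
$$
\partial_tj+4\operatorname{div}\operatorname{Re}(\nabla\bar v\otimes\nabla v)-\nabla\Delta|v|^2=4\operatorname{Re}(\bar G\nabla v)-2\nabla\operatorname{Re}(\bar vG). \tag{5.1}
$$
By Lemma 2.1(c), $\nabla u\in S$ locally in time. Also $u\in L^\infty_tL^r_x$ and $F(u)\in L^\infty_tL^{r'}_x$. Mollifying in $x$ therefore justifies (5.1) in distributions for $v=u$ and for $v=u_{>\kappa}$.

### 5.1. Dimensions $d\ge2$

The next lemma is a variant of Allard's constancy lemma [1]. Positivity is combined with a weak $(1,1)$ bound in a similar way in [6].

**Lemma 5.1.** *Let $0\le\mu\in C_c^\infty(\mathbb R^d)$ satisfy $\nabla\mu=\operatorname{div}B+f$, where the matrix field $B$ and the vector field $f$ are smooth and integrable. Then*
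$$
\|\mu\|_1\lesssim_d\|B\|_1+|\operatorname{supp}\mu|^{1/d}\|f\|_1 .
$$

*Proof.* By scaling, assume $|\operatorname{supp}\mu|=1/2$. Let $0\le\varphi\in C_c^\infty$ be radial, positive on $[-1,1]^d$, and of integral $1$. Let $\Gamma$ be the fundamental solution of $\Delta$, and put $k=\nabla\Gamma-\varphi*\nabla\Gamma$. By the mean value property, $k$ has compact support. It is integrable, and
$$
\mu-\varphi*\mu=\sum_ik_i*\partial_i\mu=\sum_{i,l}\partial_lk_i*B_{il}+\sum_ik_i*f_i .
$$
Convolution with $\partial_lk_i$ is the operator $\partial_l\partial_i\Delta^{-1}(1-\varphi*)$. It is of weak type $(1,1)$ by Calderón–Zygmund theory, and its kernel has compact support.

For a unit cube $Q$, let $Q^*$ be a fixed large dilate, and put $b_Q=\int_{Q^*}(|B|+|f|)$. Then $|\mu-\varphi*\mu|\le Cb_Q$ on $Q$, outside a set of measure at most $1/4$. In particular, this bound holds at some $x\in Q$ with $\mu(x)=0$. Hence
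$$
\int_Q\mu\lesssim(\varphi*\mu)(x)\lesssim b_Q .
$$
Sum over a tiling of $\mathbb R^d$ by unit cubes. ∎

Below, $\mathcal O(\alpha)$ denotes a function whose $L^1_x$ norm is at most $C\alpha$, uniformly in time. The constant $C$ is independent of all parameters introduced in this section.

**Lemma 5.2.** *For dyadic numbers $\kappa<K\le1$,*
$$
\operatorname{div}\Theta=-\partial_tj+\nabla\big(\Delta|u_{>K}|^2+\partial_t\beta\big)+\operatorname{div}\mathcal O(K^{1-s})+\mathcal O(\kappa), \tag{5.2}
$$
*where $j=\mathcal O(\kappa^{-s})$ and $\beta=\mathcal O(\kappa^{-2s})$ are continuous in time with values in $L^1$.*

*Proof.* Let $2^*=2d/(d-2)$, with $2^*=\infty$ if $d=2$. Since $s<1$,
$$
m<\frac{2d(p+1)}{d+2}<2^* .
$$
So $F=F(u)$ is bounded in $L^{2d/(d+2)}$. For $M\le1$, Bernstein's inequality and the equation give
$$
\begin{gathered}
\|u_M\|_2+\|u_{>M}\|_2\lesssim M^{-s},\qquad \|\nabla u_{\le M}\|_2+\|u_{\le M}\|_{2^*}\lesssim M^{1-s},\\
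\|\nabla u_{\le M}\|_{2^*}+\|\Delta u_{\le M}\|_2+\|P_{\le M}F\|_2+\|\partial_tu_{\le M}\|_2\lesssim M.
\end{gathered} \tag{5.3}
$$
Apply (5.1) with $v=u_{>\kappa}$ and $G=F-P_{\le\kappa}F$. By (5.3), $j=\mathcal O(\kappa^{-s})$ and
$$
\begin{aligned}
\bar G\nabla v&=\bar F\nabla u-\bar F\nabla u_{\le\kappa}-\overline{P_{\le\kappa}F}\,\nabla v=\bar F\nabla u+\mathcal O(\kappa),\\
\bar vG&=|u|^{p+2}-\bar u_{\le\kappa}F-\bar vP_{\le\kappa}F=|u|^{p+2}+\mathcal O(\kappa^{1-s}),\\
\nabla\bar v\otimes\nabla v&=\nabla\bar u\otimes\nabla u+\mathcal O(\kappa^{1-s}).
\end{aligned}
$$
Since $(p+2)\operatorname{Re}(\bar F\nabla u)=\nabla|u|^{p+2}$, we obtain
$$
\operatorname{div}\Theta=-\partial_tj+\nabla\Delta|v|^2+\operatorname{div}\mathcal O(\kappa^{1-s})+\mathcal O(\kappa).
$$

It remains to treat $\Delta|v|^2$. Summing over dyadic $M$,
$$
|v|^2=|u_{>K}|^2+\sum_{\kappa<M\le K}\big(|u_M|^2+2\operatorname{Re}(\bar u_Mu_{>M})\big).
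$$
By (5.3), the Laplacian of the $M$-th summand is $2\operatorname{Re}(\bar u_M\Delta u_{>M})+\mathcal O(M^{1-s})$. The equation gives
$$
\operatorname{Re}(\bar u_M\Delta u_{>M})=\partial_t\operatorname{Im}(\bar u_Mu_{>M})-\operatorname{Im}(\partial_t\bar u_M\,u_{>M})+\operatorname{Re}(\bar u_MP_{>M}F).
$$
The last two terms are $\mathcal O(M^{1-s})$. Summing in $M$ proves (5.2) with
$$
\beta=2\sum_{\kappa<M\le K}\operatorname{Im}(\bar u_Mu_{>M})=\mathcal O(\kappa^{-2s}).
$$
Continuity holds because $u\in C(\mathbb R;\dot H^s\cap\dot H^1)$, by Proposition 4.3. ∎

We now derive the contradiction. Fix a small $\varepsilon>0$.

*Step 1: a long interval on which the averaged stress is almost constant.* Let $\Sigma(t)=\int\Theta(t,x)\,dx$. By Corollary 4.4, $c\,\mathrm{Id}\le\Sigma(t)\le C\,\mathrm{Id}$ with $c>0$. Write $\Sigma_J$ for the mean of $\Sigma$ over $J$. Using the Hilbert–Schmidt norm, put
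$$
\alpha(\tau)=\sup_{|J|=\tau}|\Sigma_J|^2,\qquad \alpha_0=\inf_{\tau\ge1}\alpha(\tau).
$$
Fix $\tau\ge1$ with $\alpha(\tau)\le\alpha_0+\varepsilon^2/2$.

For every integer $n\ge1$, there is an interval $J$ of length $T=n\tau$ with $|\Sigma_J|^2\ge\alpha_0-\varepsilon^2/2$. Divide it into $n$ intervals $J_i=[t_i,t_i+\tau]$. Then
$$
\frac1n\sum_i|\Sigma_{J_i}-\Sigma_J|^2=\frac1n\sum_i|\Sigma_{J_i}|^2-|\Sigma_J|^2\le\varepsilon^2. \tag{5.4}
$$

*Step 2: smoothing in space.* Fix a dyadic $K\le1$ with $K^{1-s}\le\varepsilon$. Let $\phi_R=R^{-d}\phi(\cdot/R)$, where $0\le\phi\in C_c^\infty$ has integral $1$. For $t\in J_i$,
$$
\big\|\phi_R*\Theta(t)-\Sigma(t)\phi_R(\cdot-x(t_i))\big\|_1\lesssim\int|\Theta(t,y)|\min\Big(1,\frac{|y-x(t_i)|}R\Big)dy .
$$
By Corollary 4.4, we can fix $R$, independent of $n$, so that the right side is at most $\varepsilon$. We also require $R^{-2}K^{-2s}\le\varepsilon$. Put
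$$
\mu=\tau\sum_i\phi_R(\cdot-x(t_i)).
$$
Then $\|\mu\|_1=T$ and $|\operatorname{supp}\mu|\lesssim R^dT$. By (5.4),
$$
\phi_R*\int_J\Theta\,dt=\mu\,\Sigma_J+\mathcal O(\varepsilon T). \tag{5.5}
$$

*Step 3: conclusion.* Take $n$ large, and a dyadic $\kappa\sim T^{-1/(1+s)}$. Integrate (5.2) over $J$ and convolve with $\phi_R$. Note that
$$
\|\Delta\phi_R*|u_{>K}|^2\|_1\lesssim R^{-2}K^{-2s}\le\varepsilon .
$$
Use (5.5), and multiply by the bounded constant matrix $\Sigma_J^{-1}$. We get $\nabla\mu=\operatorname{div}B+f$, with $B$ and $f$ smooth and
$$
\|B\|_1\lesssim\varepsilon T+\kappa^{-2s}\lesssim\varepsilon T+T^{\frac{2s}{1+s}},\qquad \|f\|_1\lesssim T\kappa+\kappa^{-s}\lesssim T^{\frac s{1+s}}.
$$
Lemma 5.1 yields
$$
T\le C\varepsilon T+CT^{\frac{2s}{1+s}}+CR\,T^{\frac1d+\frac s{1+s}},
$$
where $C$ does not depend on $\varepsilon$ or $T$. Both displayed exponents are less than $1$, since $s<1$ and $d\ge2$. Taking $\varepsilon<1/(2C)$ and letting $n\to\infty$ gives a contradiction.

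### 5.2. Dimension $d=1$

Here $s<1/2$ and $u$ is bounded. We use a truncated form of the interaction identity of [4, 17].

Let $\rho=|u|^2$ and $j=2\operatorname{Im}(\bar uu_x)$. The equation and (5.1) give
$$
\rho_t+j_x=0,\qquad j_t+(\Theta-\rho_{xx})_x=0 .
$$
Put
$$
k=\frac1{2R}e^{-|x|/R},\qquad M=\Big(\tfrac12\operatorname{sgn}(x)e^{-|x|/R}\Big)*\rho .
$$
Then $M_x=\rho-k*\rho$ and $M_t=-j+k*j$. Since $\rho$ is bounded in $L^{m/2}$ and $2/m=1-2s$,
$$
\|k*\rho\|_\infty\lesssim R^{2s-1},\qquad \|M\|_\infty+\|M_x\|_\infty\lesssim_R1 .
$$
Let $\chi(x)=\chi_0((x-x(0))/(C_0T))$, where $0\le\chi_0\le1$ is a smooth bump equal to $1$ on $[-1,1]$. Choose $C_0$ so that $\chi=1$ on $\{|x-x(t)|\le T\}$ for all $t\in[0,T]$ and $T\ge1$.

We have $\chi M\in L^\infty_tH^2\cap W^{1,\infty}_tL^2$ and $j\in L_t^\infty L^2\cap W_t^{1,\infty}H^{-2}$. So we may differentiate:
$$
\begin{aligned}
\frac d{dt}\int\chi Mj={}&\int\chi\,(\rho\Theta-j^2+\rho_x^2)\\
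&+\int\chi\,\big(j\,(k*j)-\Theta\,(k*\rho)-\rho_x\,(k*\rho_x)\big)\\
&+\int\big(\chi'M\Theta+(2\chi'M_x+\chi''M)\rho_x\big).
\end{aligned}
$$
Since $j^2\le4\rho|u_x|^2$, the first line is at least $\frac{2p}{p+2}\int\chi|u|^{p+4}$. By Corollary 4.4, this is at least some $c>0$ for large $T$.

For the second line, use $|j|,|\rho_x|\le2|u||u_x|$ and
$$
2|uu_x|(x)\,|uu_x|(y)\le|u_x(x)|^2\rho(y)+\rho(x)|u_x(y)|^2 .
$$
It follows that the second line is $O(\|k*\rho\|_\infty)=O(R^{2s-1})$.

By Hölder's inequality, the third line is $O_R(T^{-1/2})$, and $|\int\chi Mj|\lesssim_RT^{1/2}$. Integrating over $[0,T]$ gives
$$
cT\le CR^{2s-1}T+C_RT^{1/2}.
$$
Taking $R$ large and then $T\to\infty$ gives a contradiction.

Thus $A_c=\infty$ in every dimension, and Theorem 1.1 is proved. ∎

## References

1. W. K. Allard, *An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled*, Proc. Sympos. Pure Math. 44 (1986).
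2. T. Cazenave, *Semilinear Schrödinger Equations*, Courant Lecture Notes 10, AMS, 2003.
3. M. Christ, A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001).
4. J. Colliander, M. Grillakis, N. Tzirakis, *Tensor products and correlation estimates with applications to nonlinear Schrödinger equations*, Comm. Pure Appl. Math. 62 (2009).
5. P. Constantin, J.-C. Saut, *Local smoothing properties of dispersive equations*, J. Amer. Math. Soc. 1 (1988).
6. G. De Philippis, F. Rindler, *On the structure of $\mathcal A$-free measures and applications*, Ann. of Math. 184 (2016).
7. C. Gao, C. Miao, J. Yang, *The intercritical defocusing nonlinear Schrödinger equations with radial initial data in dimensions four and higher*, Anal. Theory Appl. 35 (2019); arXiv:1707.04686.
8. C. Gao, Z. Zhao, *On scattering for the defocusing high dimensional inter-critical NLS*, J. Differential Equations 267 (2019); arXiv:1809.04211.
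9. P. Gérard, Y. Meyer, F. Oru, *Inégalités de Sobolev précisées*, Séminaire EDP, École Polytechnique, 1996–1997.
10. T. Kato, *An $L^{q,r}$-theory for nonlinear Schrödinger equations*, Adv. Stud. Pure Math. 23 (1994).
11. C. Kenig, F. Merle, *Scattering for $\dot H^{1/2}$ bounded solutions to the cubic, defocusing NLS in 3 dimensions*, Trans. Amer. Math. Soc. 362 (2010).
12. R. Killip, T. Tao, M. Visan, *The cubic nonlinear Schrödinger equation in two dimensions with radial data*, J. Eur. Math. Soc. 11 (2009).
13. Z. Ma, C. Miao, Y. Song, J. Zheng, *Global well-posedness and scattering for the defocusing nonlinear Schrödinger equation below energy space*, arXiv:2609.29840.
14. J. Murphy, *The defocusing $\dot H^{1/2}$-critical NLS in high dimensions*, Discrete Contin. Dyn. Syst. 34 (2014).
15. J. Murphy, *Intercritical NLS: critical $\dot H^s$-bounds imply scattering*, SIAM J. Math. Anal. 46 (2014).
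16. J. Murphy, *The radial defocusing nonlinear Schrödinger equation in three space dimensions*, Comm. Partial Differential Equations 40 (2015).
17. F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
18. P. Poláčik, P. Quittner, P. Souplet, *Singularity and decay estimates in superlinear problems via Liouville-type theorems, I*, Duke Math. J. 139 (2007).
19. D. Serre, *Divergence-free positive symmetric tensors and fluid dynamics*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018).
20. Q. Su, Z. Zhao, *Global well-posedness and scattering for the three-dimensional defocusing cubic Schrödinger equation in $H^s$, $s>1/2$*, arXiv:2609.24830.
21. J. Wang, *Global well-posedness and scattering for defocusing nonlinear Schrödinger equations on $\mathbb R^2$ at almost critical regularity*, arXiv:2612.17276.
22. J. Xie, D. Fang, *Global well-posedness and scattering for the defocusing $\dot H^s$-critical NLS*, Chinese Ann. Math. Ser. B 34 (2013).
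23. X. Yu, *Global well-posedness and scattering for the defocusing $\dot H^{1/2}$-critical nonlinear Schrödinger equation in $\mathbb R^2$*, Anal. PDE 14 (2021); arXiv:1805.03230.
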